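\documentclass[12pt,a4paper]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\P}{\mathrm{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\rmd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\W}{\mathscr{W}}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{A functional limit theorem for the Kuramoto model at the synchronization threshold}
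\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study $N$ deterministic Kuramoto oscillators with independent random frequencies, at a coupling within $O(N^{-2/5})$ of the critical one, and establish the finite-size scaling predicted in the physics literature. From a non-degenerate coherent state, the order parameter decays to size $N^{-1/5}$ in a time of order $N^{2/5}$. After rescaling, it converges to the solution of an ordinary differential equation (ODE) whose vector field is a Gaussian process. It then stays near the largest zero of this field for a polynomially longer time. Gaussian and Cauchy frequencies are covered.

The proof adapts a principle used by Dombry and Duchamps for gradient boosting: a central limit theorem for a data-dependent vector field is transferred to the trajectory by a deterministic perturbation argument. The main work is an averaging theorem that holds uniformly over the possible histories of the order parameter.
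\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivations and related works}

The Kuramoto model \cite{K75} is the standard model for the onset of synchronization. It consists of $N$ phases that evolve by
\begin{equation}\label{eq:model}
\dot\theta_j=\omega_j+\frac KN\sum_{l=1}^N\sin(\theta_l-\theta_j),\qquad 1\le j\le N,
\end{equation}
where the frequencies $\omega_j$ are drawn independently from a density $g$. Synchrony is measured by the order parameter $r_N=N^{-1}\sum_je^{i\theta_j}$. For even unimodal $g$ and $N=\infty$, Kuramoto found that a coherent state appears at $K_c=2/(\pi g(0))$. This bifurcation is now established rigorously, see \cite{C15,D16} and the review \cite{DF18}.

Much less is known for finite $N$. Strogatz \cite{S00} presents the finite-$N$ fluctuations as a main unsolved problem of the subject, and notes their amplification near $K_c$, which had been studied by Daido \cite{D90}. Hong, Chat\'e, Park and Tang \cite{HCPT07} inserted the sampling error of the frequencies into Kuramoto's self-consistency equation. They predicted that the transition is rounded over a window $|K-K_c|\asymp N^{-2/5}$, in which $|r_N|\asymp N^{-1/5}$. Scaling arguments and simulations \cite{CHK13,LYK14} added the prediction that relaxation takes a time of order $N^{2/5}$. In the usual notation for critical exponents,
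\begin{equation}\label{eq:exponents}
\bar\nu=5/2,\qquad \beta/\bar\nu=1/5,\qquad \bar z=2/5 .
\end{equation}
See \cite{HCTP15,PP24} for later non-rigorous work on these exponents, and \cite{OG25} for the fluctuations away from $K_c$.

We know of no proof of this scaling picture. The law of large numbers and the $N^{-1/2}$ error bounds of \cite{L05,C13} concern bounded time intervals, and Gr\"onwall's lemma extends them only to times of order $\log N$. The closest rigorous results concern systems driven by independent Brownian motions. Critical fluctuations for such systems were obtained by Dawson \cite{Da83} and, with disorder, by Collet and Dai~Pra \cite{CD12}. Lu\c{c}on and Poquet \cite{LP17} showed how the sampling error of the frequencies moves a noisy synchronized state. These proofs use the spectral gap provided by the noise. System~\eqref{eq:model} has no such gap, and its oscillators lock and unlock as $r_N$ varies.

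Our approach comes from a different subject. Dombry and Duchamps \cite{DD26} obtain the fluctuations of gradient boosting in two steps. They first prove, by empirical process theory, a central limit theorem (CLT) for the vector field that is uniform in its argument. Because of this uniformity, the dependence of the trajectory on the sample does no harm. They then pass to the trajectory by a deterministic perturbation result and a Skorokhod representation. We follow this scheme near a degenerate equilibrium, at the scale where the Gaussian part of the field is as large as the drift. Our main result, Theorem~\ref{thm:main}, states that if $N^{2/5}(1/K_c-1/K)\to\lambda$, then
\[
\big(K_cN^{1/5}|r_N(N^{2/5}\tau)|\big)_{\tau>0}\xrightarrow{d}(X_\tau)_{\tau>0},
\]
where $X$ comes down from $+\infty$ according to
\begin{equation}\label{eq:limit}
c_1\dot X=\lambda X-c_3X^3+\frac{\W(X)}{X},\qquad
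\W(x)=\sqrt{2g(0)}\int_0^x\sqrt{x^2-\omega^2}\rmd B_\omega .
\end{equation}
Here $c_1,c_3$ are explicit constants and $B$ is a standard Brownian motion indexed by frequency. The equation for the equilibria of~\eqref{eq:limit} is a functional form of the heuristic equation of \cite{HCPT07}.

Two difficulties are absent from \cite{DD26}. The sampling error depends on the whole past of $r_N$, over a time interval that grows with $N$. Moreover, its natural size $N^{-1/2}$ is larger than the drift $N^{-3/5}$, so that most of it must be shown to average out. To handle this we combine Vapnik--Chervonenkis (VC) bounds with several classical tools: the M\"obius structure of the oscillators \cite{WS94,MMS09}, analytic continuation in the frequency \cite{OA08}, the nonlinear Plancherel identity for Dirac systems \cite{De06}, and the control of Lyapunov exponents by their values at complex frequencies, as in \cite{CS83}.

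\subsection{Outline of the paper}

Section~\ref{sec:ODE} gives a perturbation result for scalar ODEs that come down from infinity. Section~\ref{sec:pop} reduces the dynamics to one complex amplitude and describes the infinite system at $K_c$. Section~\ref{sec:finite} states the CLT for the vector field, the averaging theorem and the main result. Proofs are in Section~\ref{sec:proofs}, and three technical lemmas are in Appendix~\ref{app}.

\subsection{Framework and notation}

\paragraph{The sample.} Let $\T$ be the unit circle of $\mathbb C$ and $\nu$ a probability measure on $\T$. The pairs $(e^{i\theta_j(0)},\omega_j)$ are independent with law $\P=\nu(\mathrm dz)\,g(\omega)\mathrm d\omega$. Their empirical measure is $\P_N$, and $\P[f]$, $\P_N[f]$ denote integrals. The following assumption is in force throughout.

\begin{assumption}\label{ass:g}
The density $g$ is even, $g(\omega)<g(0)$ for $\omega\ne0$, and $g''(0)<0$. For some $\eta_*>0$, it extends holomorphically to $|\Im\zeta|<2\eta_*$, with $|g(\zeta)|\le C(1+|\zeta|)^{-2}$.
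\end{assumption}

Centered Gaussian and Cauchy densities satisfy it. We set
\[
c_1=\frac12\int_\R\frac{g(0)-g(\omega)}{\omega^2}\rmd\omega,\qquad
c_3=\frac{\pi|g''(0)|}{16},\qquad k=\frac{2c_3}{c_1},\qquad \eps=N^{-1/5}.
\]

\paragraph{Driven oscillators.} A \emph{signal} is a continuous complex function $q$ of time. For $|z|\le1$ and $\Im\zeta\ge0$, let $Z_t=Z_t(z,\zeta)$ solve
\begin{equation}\label{eq:riccati}
\dot Z=i\zeta Z+\tfrac12(q-\bar qZ^2),\qquad Z_0=z .
\end{equation}
Since $\frac{\mathrm d}{\mathrm dt}|Z|^2=-2\Im\zeta\,|Z|^2+\Re(\bar qZ)(1-|Z|^2)$, we have $|Z_t|\le1$ and
\begin{equation}\label{eq:damping}
|Z_t|\le e^{-t\Im\zeta}|z|+\frac12\int_0^te^{-(t-u)\Im\zeta}|q(u)|\rmd u .
\end{equation}
The function $Z_t$ is continuous in $(z,\zeta)$ and holomorphic in each variable in the interior of its range. The \emph{sampling error} of the signal is
\[
\xi_q(t)=(\P_N-\P)[Z_t].
\]
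For the signal $q=Kr_N$, equation~\eqref{eq:model} says that $e^{i\theta_j(t)}=Z_t(e^{i\theta_j(0)},\omega_j)$, so that
\begin{equation}\label{eq:closure}
q(t)/K=\P[Z_t]+\xi_q(t).
\end{equation}

\paragraph{Other notation.} We write $\varphi_x(\omega)=\sqrt{(x^2-\omega^2)_+}$. The Poisson kernel is $\pi_\eta(x)=\eta/(\pi(x^2+\eta^2))$, and $f_\eta=\pi_\eta*f$ for a function $f$ of the frequency. The norm of $L^1(\R)$ is $\|\cdot\|_1$. Constants $c,C>0$ do not depend on $N$, which is always taken large enough.

\section{Perturbation analysis of ODEs started at infinity}\label{sec:ODE}

Let $E$ be the separable Banach space of continuous $h:[0,\infty)\to\R$ such that $h(0)=0$ and $h(u)/(1+u)$ has a finite limit at infinity, with norm $\sup_u|h(u)|/(1+u)$. To $h\in E$ we associate the vector field $b(u)=-ku^2+h(u)$. We call $h$ \emph{regular} if the largest zero $u_*$ of $b$ is positive and $b$ takes positive values in every left neighborhood of $u_*$.

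For regular $h$, the equation $\dot U=b(U)$ has exactly one solution on $(0,\infty)$ with $U(0+)=\infty$, the \emph{entrance solution}. Indeed, such a solution satisfies $\int_{U(\tau)}^\infty|b|^{-1}=\tau$ while $U(\tau)>u_*$, and it cannot leave $u_*$ in either direction. It is non-increasing, $\tau U(\tau)\to1/k$ as $\tau\to0$, and $U(\tau)\to u_*$ as $\tau\to\infty$.

A \emph{$\delta$-solution} for $h$ is a continuous function $V\ge0$, defined on a closed interval with left endpoint $\tau_0\in(0,\delta]$, such that $|\tau_0V(\tau_0)-1/k|\le\delta$ and
\begin{equation}\label{eq:approx}
\Big|V(\tau)-V(\sigma)-\int_\sigma^\tau b(V)\Big|\le\frac{\delta}{\sigma\wedge1}
\qquad\text{whenever }\sigma\le\tau\le\sigma+(\sigma\wedge1).
\end{equation}

\begin{proposition}\label{prop:perturb}
Let $h_N\to h$ in $E$, where $h$ is regular with entrance solution $U$. Let $U_N$ be a $\delta_N$-solution for $h_N$, with $\delta_N\to0$. Then $\sup|U_N/U-1|\to0$, the supremum being over the domain of $U_N$.
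\end{proposition}

\begin{corollary}\label{cor:perturb}
Let $h_N$ and $U_N$ be functions of the sample. Assume that $h_N\xrightarrow{d}h$ in $E$, that $h$ is almost surely regular, and that $U_N$ is a $\delta_N$-solution for $h_N$ with probability tending to one, where $\delta_N\to0$. Then $h$ and the samples can be realized on one probability space so that $\sup|U_N/U-1|\to0$ in probability.
\end{corollary}

These statements play the role of Proposition~2.1 and Corollary~2.3 of \cite{DD26}. No linearization takes place here, and the time interval is unbounded.

\section{Critical relaxation of the infinite system}\label{sec:pop}

\subsection{Reduction to one amplitude}

Let $\Gamma=\R+i\eta_*$. For a bounded function $f$ on $\operatorname{supp}\nu\times\Gamma$, let $\|f\|$ be its supremum norm and
\[
\av f=\int\nu(\mathrm dz)\int_\Gamma f(z,\zeta)g(\zeta)\rmd\zeta .
\]
Cauchy's theorem gives $\P[Z_t]=\av{Z_t}$. We split $Z_t$ into an amplitude and a remainder:
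\begin{equation}\label{eq:py}
p(t)=\frac1{c_1}\av{iZ_t/\zeta},\qquad y_t=Z_t-\frac{ip(t)}{2\zeta}.
\end{equation}
The next proposition is a forced version of the center manifold reductions of \cite{C15,D16}.

\begin{proposition}\label{prop:reduction}
Let $q$ be a signal with $q/K=\P[Z_t]+\xi$, and let $\Delta=1/K_c-1/K$. Then
\begin{align}
q-p&=K_c\big(\av y+\xi+\Delta q\big),\label{eq:qp}\\
c_1\dot p&=\Delta q+\xi-c_3\bar qp^2+O\big(|q|\,\|y\|\,(|p|+\|y\|)\big),\label{eq:p}
\end{align}
and, for $t\ge t_1\ge0$,
\begin{equation}\label{eq:y}
\|y_t\|\le Ce^{-c(t-t_1)}\|y_{t_1}\|+C\int_{t_1}^te^{-c(t-u)}\big(|\xi|+|\Delta q|+|q|(|p|+\|y\|)^2\big)\rmd u .
\end{equation}
The constants depend only on $g$.
\end{proposition}

\subsection{Large time asymptotics}

The infinite system at $K_c$ is described by the unique signal $q^\infty$ with $q^\infty(t)=K_c\P[Z_t]$, see \cite{L05}. We say that $\nu$ is \emph{degenerate} if $q^\infty$ decays exponentially fast. The uniform law is degenerate, since then $q^\infty=0$.

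For $\rho\in(0,1)$, let $\nu_\rho$ be the law with density $(1-\rho^2)/|z-\rho|^2$ with respect to the uniform law. Its mean is $\rho$. Let $\nu_1$ be the Dirac mass at $1$, which is the fully synchronized state.

\begin{proposition}\label{prop:pop}
\begin{enumerate}[(i)]
\item If $\nu$ is non-degenerate, then for the signal $q^\infty$ we have $t|p(t)|^2\to1/k$ and $\|y_t\|=O(t^{-3/2})$.
\item The law $\nu_\rho$ is non-degenerate for all but finitely many $\rho\in(0,1]$. If $g$ is a Cauchy density, there is no exception.
\end{enumerate}
\end{proposition}

\section{Critical fluctuations of the finite system}\label{sec:finite}

\subsection{Fluctuations of the vector field}

Fix a small $\gamma\in(0,1/8)$ and put
\[
R=\log\log N,\qquad t_0=\sqrt{\log N},\qquad T=\eps^{-2-\gamma},\qquad a(t)=\max(t^{-1/2},\eps).
\]
The function $a$ is the expected size of the order parameter. We introduce a deterministic class of signals that will turn out to contain $Kr_N$.

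\begin{definition}\label{def:adm}
Let $q$ be a signal on $[0,T_*]$, $T_*\le T$, with $|q|\le2K_c$, and let $p$ be a $C^1$ function on the possibly empty interval $[t_0,T_*]$. The pair $(q,p)$ is \emph{admissible} if
\begin{align}
&|q(t)-q(t')|\le R\big(|t-t'|^{1/2}+\eps^2\big)&&\text{for }t,t'\le t_0,\label{eq:A1}\\
&|p|\le Ra\quad\text{and}\quad|q-p|+|\dot p|\le R^4a^{17/8}&&\text{on }[t_0,T_*].\label{eq:A2}
\end{align}
A \emph{window} is an interval $[s,t]\subset[t_0,T_*]$ with $t-s\le a(s)^{-2}$.
\end{definition}

If $q$ is constant, the long-time average of $\Re(\bar qZ_t)$ is $\varphi_{|q|}(\omega)$ for all but at most one initial phase. This suggests the rescaled field
\[
\W_N(x)=\eps^{-4}(\P_N-\P)[\varphi_{\eps x}].
\]

\begin{theorem}\label{thm:field}
\begin{enumerate}[(i)]
\item The functions $u\mapsto\W_N(\sqrt u)$ converge in distribution in $E$ to $u\mapsto\W(\sqrt u)$. For each $\lambda\in\R$, the function $h(u)=\frac2{c_1}(\lambda u+\W(\sqrt u))$ is almost surely regular.
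\item If $\gamma$ is small enough, then with probability tending to one, all admissible pairs and all their windows satisfy
\begin{gather}
\sup_{u\le T_*}|\xi_q(u)|\le\tfrac12\eps^{17/8},\label{eq:N1}\\
\Big|\int_s^t\Big(\Re(\bar q\,\xi_q)-\eps^4\,\W_N(|p|/\eps)\Big)\rmd u\Big|\le\eps^{1/500}a(s)^2 .\label{eq:N2}
\end{gather}
\end{enumerate}
\end{theorem}

\subsection{Functional limit theorem}

Let $U$ be the entrance solution for the function $h$ of Theorem~\ref{thm:field}. Then $X=\sqrt U$ is the unique solution of~\eqref{eq:limit} with $X_{0+}=\infty$. As $\tau\to\infty$ it decreases to
\begin{equation}\label{eq:Xstar}
X_\infty=\max\big\{x>0:\ c_3x^2=\lambda+\W(x)/x^2\big\},
\end{equation}
which is almost surely positive and finite.

\begin{theorem}\label{thm:main}
Let $g$ satisfy Assumption~\ref{ass:g}, let $\nu$ be non-degenerate, and let $K=K_N$ satisfy $N^{2/5}(1/K_c-1/K_N)\to\lambda\in\R$. There are $\gamma>0$ and a realization of $B$ and of the samples on one probability space such that
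\[
\sup_{\sqrt{\log N}\le t\le N^{(2+\gamma)/5}}\left|\frac{K_cN^{1/5}|r_N(t)|}{X_{N^{-2/5}t}}-1\right|\longrightarrow0\qquad\text{in probability.}
\]
In particular:
\begin{enumerate}[(i)]
\item $\big(K_cN^{1/5}|r_N(N^{2/5}\tau)|\big)_{\tau>0}\xrightarrow{d}X$ for the topology of locally uniform convergence on $(0,\infty)$;
\item if $N^{-2/5}t_N\to\infty$ and $t_N\le N^{(2+\gamma)/5}$, then $K_cN^{1/5}|r_N(t_N)|\xrightarrow{d}X_\infty$.
\end{enumerate}
\end{theorem}

\begin{remark}
The initial law does not depend on $N$, so the scales $N^{-1/5}$ and $N^{2/5}$ are produced by the dynamics. By~\eqref{eq:Xstar}, $X_\infty\to0$ as $\lambda\to-\infty$, while $X_\infty\sim\sqrt{\lambda/c_3}$ as $\lambda\to+\infty$, which is Kuramoto's square-root law. The transition thus takes place within the window, and all three exponents in~\eqref{eq:exponents} are obtained. The limit does not depend on $\nu$. By Brownian scaling, it depends on $g$ only through the units of $X$, $\tau$ and $\lambda$.
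\end{remark}

\begin{remark}
The theorem does not describe the limit $t\to\infty$ at fixed $N$, nor the growth of $r_N$ from uniform initial phases. For Gaussian frequencies it applies to $\nu_\rho$ for all but finitely many $\rho$, but we have not excluded that $\rho=1$ is an exception.
\end{remark}

\section{Proofs}\label{sec:proofs}

\subsection{Preliminaries on empirical processes}

We say that a class of functions has \emph{entropy at most $D$} if, for every finitely supported probability measure $Q$, it is covered by $e^D$ balls of radius $C/N$ in $L^2(Q)$. All suprema over classes below reduce to countable ones by continuity. The following bound is standard.

\begin{lemma}\label{lem:max}
Let $\mathcal C$ have entropy at most $D\ge1$. Assume that $|f|\le H$ and $\P[|f|^2]\le\sigma^2$ on $\mathcal C$, with $H\ge1$. Then
\[
\E\sup_{f\in\mathcal C}|(\P_N-\P)[f]|\le C\big(\sigma\sqrt{D/N}+HD/N\big).
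\]
\end{lemma}

\begin{proof}
We may assume that the functions are real. By symmetrization, the left side is at most twice the expected Rademacher supremum $\mathcal R$. Covering in $L^2(\P_N)$ and the maximal inequality for finitely many sub-Gaussian variables give $\mathcal R\le C/N+C\sqrt{D/N}\,(\E\sup\P_N[f^2])^{1/2}$. Symmetrization and the contraction principle give $\E\sup\P_N[f^2]\le\sigma^2+CH\mathcal R$. Solving for $\mathcal R$ proves the claim.
\end{proof}

We use the following \emph{VC criterion} \cite[Section~2.6]{vW96}. Consider real functions bounded by $N$ whose subgraphs are sets $\{v>0\}$, with $v$ in a fixed vector space of dimension $d$. They form a class of entropy at most $Cd\log N$. This applies with $d=4$ to the translates of $\eta\pi_\eta$, for which $\sigma^2\le C\eta$. Hence $e_\eta(x)=(\P_N-\P)[\pi_\eta(x-\cdot)]$ satisfies
\begin{equation}\label{eq:e}
\E\|e_\eta\|_\infty\le C(N\eta)^{-1/2}\log N,\qquad\eta\ge1/N.
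\end{equation}

\subsection{Preliminaries on the Riccati equation}

Fix a signal and an interval $[s,t]$. Let $m_u(\zeta)$ solve the equation in~\eqref{eq:riccati} with $m_s=0$, and put
\[
\Psi(\zeta)=\int_s^t\bar q\,m_u(\zeta)\rmd u,\qquad\Lambda(\omega)=\Re\Psi(\omega)\quad(\omega\in\R).
\]
The next lemma collects classical facts from scattering theory (see \cite{De06}), which we prove in our normalization.

\begin{lemma}\label{lem:scat}
\begin{enumerate}[(i)]
\item There is a function $\beta$, holomorphic in the upper half-plane and continuous on its closure, with $|\beta|<1$ and
\[
\int_s^t\bar qZ_u\rmd u=\Psi+2\log(1+\beta Z_s).
\]
On $\R$ we have $0\le\Lambda\le\int_s^t|q|$ and $|\beta|^2=1-e^{-\Lambda}$.
\item $\displaystyle\int_\R\Lambda=\frac\pi2\int_s^t|q|^2$, and $\displaystyle\Psi(\zeta)=\frac i\pi\int_\R\frac{\Lambda(x)}{\zeta-x}\rmd x$ for $\Im\zeta>0$.
\item For each $\omega$, the function $\eta\mapsto\Lambda_\eta(\omega)+\eta(t-s)$ is non-decreasing on $[0,\infty)$, with $\Lambda_0=\Lambda$.
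\end{enumerate}
\end{lemma}

\begin{proof}
Solutions of the Riccati equation are ratios $\psi_1/\psi_2$, where
\begin{equation}\label{eq:dirac}
\dot\psi=\frac12\begin{pmatrix}i\zeta&q\\ \bar q&-i\zeta\end{pmatrix}\psi .
\end{equation}
Let $M(t,s)$ be the propagator. The form $|\psi_2|^2-|\psi_1|^2$ has derivative $\Im\zeta\,|\psi|^2\ge0$. Therefore $M_{21}z+M_{22}\ne0$ for $|z|\le1$, and $\beta=M_{21}/M_{22}$ has modulus less than one. Integrate $2\dot\psi_2/\psi_2=\bar q\psi_1/\psi_2-i\zeta$ from the initial vectors $(0,1)$ and $(Z_s,1)$. This gives $2\log M_{22}=\Psi-i\zeta(t-s)$ and the identity in (i). For real $\zeta$ the form is conserved, so $|M_{22}|^2-|M_{21}|^2=1$. Together with $|m|\le1$, this proves (i).

The function $\Psi$ is bounded and holomorphic, so $\Re\Psi(\omega+i\eta)=\Lambda_\eta(\omega)$. By~\eqref{eq:damping} and Duhamel's formula, $\eta\,m_u(i\eta)\to q(u)/2$ boundedly for $u>s$ as $\eta\to\infty$. Also $\eta\Lambda_\eta(0)\to\pi^{-1}\int\Lambda$ by monotone convergence. This gives the first formula in (ii). The two sides of the second have the same real part and vanish at $i\infty$.

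For (iii), let $\beta_u$ be the ratio attached to $M(t,u)$. At $\zeta=\omega+i\eta$ we have $\partial_\eta M(t,s)=\frac12\int_s^tM(t,u)\operatorname{diag}(-1,1)M(u,s)\rmd u$. Dividing the $(2,2)$ entry by that of $M(t,s)=M(t,u)M(u,s)$ yields
\[
\partial_\eta\log|M_{22}|^2=\int_s^t\Re\frac{1-\beta_um_u}{1+\beta_um_u}\rmd u\ge0 .\qedhere
\]
\end{proof}

\subsection{Proofs related to Section~\ref{sec:ODE}}

\begin{proof}[Proof of Proposition~\ref{prop:perturb}]
Let $b_N$ be the field of $h_N$. Continuing $U_N$ by a non-negative exact solution, which exists by Peano's theorem since $b_N(0)=0$, we may assume that its domain is unbounded.

\emph{Step 1. Small times.} Let $0<\vartheta\le k/4$, and suppose that $|(\sigma U_N(\sigma))^{-1}-k|\le\vartheta$ for some small $\sigma$. By~\eqref{eq:approx}, the function $w(x)=\sigma U_N(\sigma x)$ satisfies, for $1\le x\le2$,
\[
w(x)=w(1)-k\int_1^xw^2+O\Big(\delta_N+\sigma+\sigma\sup_{[1,x]}w\Big).
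\]
Without the error term, $1/w$ would be affine with slope $k$. Gr\"onwall's lemma therefore gives
\[
|(xw(x))^{-1}-k|\le\vartheta/x+C(\delta_N+\sigma).
\]
We can iterate over doubling times as long as $C(\delta_N+\sigma)\le\vartheta/2$. Hence there is $\tau_1=\tau_1(\vartheta)\in(0,1)$ such that $|(\tau U_N(\tau))^{-1}-k|\le2\vartheta$ for $\tau\le\tau_1$ and large $N$.

\emph{Step 2. Barriers.} For $\tau_1\le\sigma\le\tau$, the left side of~\eqref{eq:approx} is at most $\delta_N\tau_1^{-2}(1+\tau-\sigma)$, by summation. Suppose that $b\le-c<0$ on $[v,v']$, where $v<v'$. An upward crossing of this interval during $[\sigma,\tau]$ would give
\[
v'-v\le-\tfrac c2(\tau-\sigma)+\delta_N\tau_1^{-2}(1+\tau-\sigma),
\]
which is impossible for large $N$. In the same way, $U_N$ cannot cross downward an interval on which $b>0$.

\emph{Step 3. Conclusion.} By Steps 1 and 2, the $U_N$ are locally uniformly bounded on $(0,\infty)$. By~\eqref{eq:approx} they are asymptotically equicontinuous, and every limit point solves $\dot U=b(U)$ with $U(0+)=\infty$. Thus $U_N\to U$ locally uniformly. Since $h$ is regular, there are barriers arbitrarily close to $u_*$ on both sides, so the convergence is uniform on $[\tau_1,\infty)$. We conclude using $U\ge u_*>0$ on this interval and Step~1 near zero.
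\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:perturb}]
As $E$ is separable, Skorokhod's theorem realizes $h_N\to h$ almost surely. Draw each sample from its conditional law given $h_N$. Every subsequence has a further subsequence along which, almost surely, $U_N$ is eventually a $\delta_N$-solution. Proposition~\ref{prop:perturb} applies along it.
\end{proof}

\subsection{Proofs related to Section~\ref{sec:pop}}

\begin{proof}[Proof of Proposition~\ref{prop:reduction}]
Since $g$ is even, contour integration gives
\[
\av{i/\zeta}=\pi g(0)=2/K_c,\qquad\av{\zeta^{-2}}=-2c_1,\qquad\av{i\zeta^{-3}}=\pi g''(0)/2 .
\]
Hence $\av{y/\zeta}=0$ and $\av Z=\av y+p/K_c$, which gives~\eqref{eq:qp}. By~\eqref{eq:riccati},
\[
c_1\dot p=-\av Z+q/K_c-\tfrac12\bar q\av{iZ^2/\zeta}=\Delta q+\xi-\tfrac12\bar q\av{iZ^2/\zeta},
\]
and substituting $Z=ip/(2\zeta)+y$ gives~\eqref{eq:p}. Next,
\begin{equation}\label{eq:ydot}
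\dot y=i\zeta y+\tfrac{K_c}2\av y+F,\qquad F=\tfrac{K_c}2(\xi+\Delta q)-\tfrac12\bar qZ^2-\frac{i\dot p}{2\zeta},
\end{equation}
and $\|F\|$ is at most a constant times the bracket in~\eqref{eq:y}.

Take $t_1=0$ for simplicity, and write $n=\av y=\av{(1-i/\zeta)y}$. Duhamel's formula gives a Volterra equation $n=f+\kappa*n$, where
\[
\kappa(t)=\tfrac{K_c}2\av{(1-i/\zeta)e^{i\zeta t}},\qquad
|f(t)|\le Ce^{-\eta_*t}\|y_0\|+C\int_0^te^{-\eta_*(t-u)}\|F\|\rmd u .
\]
We have $|\kappa(t)|\le Ce^{-\eta_*t}$, and the Laplace transform of $\kappa$ satisfies
\[
1-\hat\kappa(w)=(1-\mathcal D(w))(1+1/w),\qquad\mathcal D(w)=\tfrac{K_c}2\av{(w-i\zeta)^{-1}} .
\]
At $w=0$ this equals $-\mathcal D'(0)=K_cc_1\neq0$. For $w=\eta+ix\ne0$ with $\eta\ge0$, we have $\Re\mathcal D(w)=g_\eta(x)/g(0)<1$. Since $\hat\kappa$ vanishes at infinity, $1-\hat\kappa$ has no zero in $\Re w\ge-c$ for some $c\in(0,\eta_*)$.

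By the Paley--Wiener theorem \cite[Chapter~2, Theorem~4.1]{GLS90}, an integrable kernel whose Laplace transform omits the value $1$ on the closed right half-plane has an integrable resolvent. Applied to $e^{ct}\kappa$, this bounds $|n|$ by the right side of~\eqref{eq:y}. Duhamel's formula for~\eqref{eq:ydot} then gives the same bound for $\|y\|$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pop}]
Here $q=q^\infty$ and $\xi=\Delta=0$.

\emph{Step 1. The state becomes small.} Lemma~\ref{lem:scat} on $[0,t]$ gives
\[
g(0)\int\Lambda=\frac1{K_c}\int_0^t|q|^2=\P\Big[\Re\int_0^t\bar qZ\Big]\le\int\Lambda g+\log4 .
\]
As $0\le\Lambda\le K_ct$, it follows that $\int\Lambda\le2xK_ct+C(x)$ for every $x>0$. So $\int_0^t|q|^2=o(t)$, and $\liminf_t\|Z_t\|=0$ by~\eqref{eq:damping}.

\emph{Step 2. Proof of (i).} Choose $t_1$ with $\|Z_{t_1}\|$ small, and let $Y(t)\ge\|y_t\|$ be the right side of~\eqref{eq:y}. Then
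\begin{equation}\label{eq:Y}
\dot Y\le-cY+C(|p|+Y)^3,\qquad c_1\dot p=-c_3|p|^2p+O\big(Y(|p|+Y)^2\big).
\end{equation}
While $V=|p|^2+Y^2$ is small, these imply $\dot V\le-c'V^2$ with $c'>0$. Hence $V$ decreases to zero.

Fix $A\ge1$. In the cone $Y<A|p|$ we have $|\dot p|\le C_A|p|^3$ and $\frac{\mathrm d}{\mathrm dt}(Y/|p|)\le-cY/|p|+C_A|p|^2$. If $V$ is small in terms of $A$, a trajectory in the cone therefore stays there, and $Y/|p|\to0$. Then $\frac{\mathrm d}{\mathrm dt}|p|^{-2}\to k$, and $Y=O(t^{-3/2})$ by~\eqref{eq:Y}. In this case $t|q|^2\to1/k$, so $\nu$ is non-degenerate. If the trajectory never enters the cone with $A=1$, then $|p|\le Y\le Y(t_1)e^{-c(t-t_1)/2}$, and $\nu$ is degenerate.

\emph{Step 3. Proof of (ii).} Poisson's formula gives $\int Z_t(z,\zeta)\nu_\rho(\mathrm dz)=Z_t(\rho,\zeta)$. We may thus replace $\nu_\rho$ by the Dirac mass at the point $\rho$ of the closed disc, to which Proposition~\ref{prop:reduction} and Step~2 apply unchanged. The signal is real because $g$ is even. For the standard Cauchy density, $q=2Z_t(\rho,i)$, so $\dot q=-q^3/4$ and every $\nu_\rho$ is non-degenerate. Other Cauchy densities follow by scaling.

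For general $g$, let $\mathcal S\subset(0,1]$ be the set of degenerate values. We have $p(0)=\pi g(0)\rho/c_1$ and $\|y_0\|\le C\rho$. For small $\rho$ the trajectory thus starts in a fixed cone, and $\rho\notin\mathcal S$. Being small and in the cone at a given time is an open condition, so $\mathcal S$ is compact.

Let $\rho_*\in\mathcal S$, and take $t_1$ large. With $\bar q$ replaced by $q$, the equations for $(p,y)$ are complex polynomial. So $(p(t_1),y_{t_1})$ is holomorphic in $\rho$ near $\rho_*$. Moreover $\dot p$ and $F$ are cubic in $(p,y)$, with $\av{F/\zeta}=0$. Given a small $y_{t_1}$ with $\av{y_{t_1}/\zeta}=0$, consider~\eqref{eq:ydot} together with the equation for $p$ integrated backward from $p(\infty)=0$. By the linear estimate proved above, this system is a contraction on a small ball for the norm $\sup_{t\geq t_1}e^{c(t-t_1)/2}(|p|+\|y\|)$. Its solution gives $p(t_1)=\mathfrak h(y_{t_1})$ with $\mathfrak h$ holomorphic.

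By Step~2, a value $\rho$ near $\rho_*$ is degenerate exactly when this analytic equation holds. So every accumulation point of $\mathcal S$ is interior to $\mathcal S$ in $(0,1]$. The accumulation points then form an open and closed proper subset of $(0,1]$. There are none, and $\mathcal S$ is finite.
\end{proof}

\subsection{Proofs related to Section~\ref{sec:finite}}

From now on, $x\lesssim y$ means $x\le CR^Cy$, and $x\preccurlyeq y$ means $x\le C\eps^{-C\gamma}y$ with an absolute constant in the exponent. The second notation absorbs powers of $R$ and of $\log N$. Note that $R^Ca(t)^c\to0$ uniformly in $t\ge t_0$, for all $c,C>0$. For $\Omega>0$ we write $\bar\Omega=\Omega\wedge1$. A \emph{block at scale $\Omega$} is an interval contained in $\{\Omega\le|\omega|\le2\Omega\}$.

\begin{proof}[Proof of Theorem~\ref{thm:field} (i)]
Let $B_N(x)=\eps^{-3}(\P_N-\P)[\mathbf 1_{|\omega|\le\eps x}]$. Since $N\eps\to\infty$ and $\eps^{-3}=\sqrt{N/\eps}$, this local empirical process converges in distribution, locally uniformly, to $\sqrt{2g(0)}B$. The maximal inequality for VC classes gives $\E\sup_{[0,x]}|B_N|\le C\sqrt x$. See \cite[Sections~19.5--19.6]{vdV98} for both facts. We have
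\[
\W_N(x)=x\int_0^1B_N(xv)\frac{v\rmd v}{\sqrt{1-v^2}},
\]
and the same formula relates $\W$ to $\sqrt{2g(0)}B$. This gives locally uniform convergence. Summing over dyadic ranges gives $\E\sup_{x\ge x_0}|\W_N(x)|/x^2\le Cx_0^{-1/2}$, and likewise for $\W$. Convergence in $E$ follows.

The variable $\W(x)$ is centered Gaussian with variance $\frac43g(0)x^3$. So the probability that $b(x^2)>0$ tends to $1/2$ as $x\to0$. By Blumenthal's zero--one law, $b$ is almost surely positive at arbitrarily small points, and $u_*>0$.

If $b\le0$ on a left neighborhood of $u_*$, then $\max_{[u_1,u_2]}b(u)/u=0$ for some rationals $0<u_1<u_2$. On $[0,\sqrt{u_2}]$, decompose $B$ into its linear interpolation and an independent bridge. The linear part contributes to $b(u)/u$ a non-degenerate Gaussian variable that does not depend on $u$. The maximum therefore has no atom, and $h$ is almost surely regular.
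\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:field} (ii)]
For a window $[s,t]$ of an admissible pair, let $\Lambda$ be as in Lemma~\ref{lem:scat} and define
\begin{equation}\label{eq:LSG}
L=\Re\int_s^t\bar qZ_u\rmd u,\qquad S=\int_s^t\varphi_{|p(u)|}\rmd u,\qquad G=L-\Lambda_{\eps^4}.
\end{equation}
The integral in~\eqref{eq:N2} is $(\P_N-\P)[L-S]$. We prove that
\begin{equation}\label{eq:goal}
\E\sup|\xi_q(t)|\preccurlyeq\eps^{13/6},\qquad\E\sup a(s)^{-2}\big|(\P_N-\P)[L-S]\big|\preccurlyeq\eps^{1/240},
\end{equation}
the suprema being over all admissible pairs, times and windows. Since $13/6>17/8$, the theorem follows for small $\gamma$ by Markov's inequality. Below, the \emph{contribution} of a term $f$ means the expectation of the supremum of $|(\P_N-\P)[f]|$. As $g$ is bounded, bounds in $L^2(\mathrm d\omega)$ that are uniform in $z$ are also bounds in $L^2(\P)$.

\medskip
\emph{Step 1. The first estimate.} By Lemma~\ref{lem:fast}, the frequencies $|\omega|>\eps^{-1/3}$ contribute $\preccurlyeq\eps^{5/2}$. On $|\omega|\le\eps^{2/3}$, Lemma~\ref{lem:entropy} gives entropy $D\preccurlyeq\eps^{-4/3}$, and $\sigma^2\le C\eps^{2/3}$. By Lemma~\ref{lem:max}, this range contributes $\preccurlyeq\eps^{13/6}$.

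Cut the remaining frequencies into $O(\log N)$ blocks, and consider one of them, at scale $\Omega\in[\eps^{2/3},\eps^{-1/3}]$. Put $s_0=t_0\wedge t$ and $s_{j+1}=(s_j+a(s_j)^{-2})\wedge t$, until $s_n=t$. Then $n\preccurlyeq1$. Let $\chi_j$ be the phase given by Lemma~\ref{lem:window}(iii) for the window $[s_{j-1},s_j]$. We have
\[
Z_t=Z_{s_0}e^{i(\chi_1+\dots+\chi_n)}+\sum_{j=1}^n\big(Z_{s_j}-Z_{s_{j-1}}e^{i\chi_j}\big)e^{i(\chi_{j+1}+\dots+\chi_n)} .
\]
Each phase here is a combination of $\omega$, $\omega^{-1}$ and $\omega^{-2}$ with coefficients bounded by $N$. These factors add only $O(\log N)$ to the entropy. The first term has $D\preccurlyeq\eps^{-1/3}$ and contributes $\preccurlyeq\eps^{7/3}$. For the $j$th term of the sum, with $a=a(s_{j-1})$, Lemmas~\ref{lem:entropy} and~\ref{lem:window}(iii) give
\[
D\preccurlyeq a^{-2}\Omega+a^{-1},\qquad\sigma^2\lesssim\min(\Omega,a^2\bar\Omega^{-2})\le a\,\Omega^{1/2}\bar\Omega^{-1}.
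\]
Thus $D\sigma^2\preccurlyeq\Omega\bar\Omega^{-2}+\Omega^{1/2}\bar\Omega^{-1}\le2\eps^{-2/3}$ and $D/N\preccurlyeq\eps^{8/3}$. Each term contributes $\preccurlyeq\eps^{13/6}$, which proves the first estimate.

\medskip
For the second estimate it suffices to treat separately the $O(\log N)$ dyadic ranges of $a(s)$. So fix $a\ge\eps$, consider windows with $a\le a(s)<2a$, and write
\[
L-S=(\Lambda-S)_{\eps^4}+(S_{\eps^4}-S)+G .
\]

\emph{Step 2. The first two terms.} Let $f=\Lambda-S$. Since $f_\eta-f_{2\eta}=\pi_\eta*(f-f_\eta)$ and $f_\eta\to0$ uniformly as $\eta\to\infty$,
\[
(\P_N-\P)[f_{\eps^4}]=\sum_{\eta=2^j\eps^4,\ j\ge0}\int(f-f_\eta)\,e_\eta .
\]
By Lemma~\ref{lem:window}(ii), $\|f-f_\eta\|_1\lesssim\min(a^{1/60},(\eta/a)^{2/3})+a^2$. We use~\eqref{eq:e} and split the sum at $\eta=a^{1+1/40}$. The contribution is
\[
\preccurlyeq\eps^{5/2}a^{-1/2+1/240}+\eps^{1/2}a^2\le2\eps^{1/240}a^2 .
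\]
The function $S_{\eps^4}-S$ has total variation $\lesssim a^{-3/2}\eps^2$. The empirical distribution function has expected uniform error $O(N^{-1/2})$. Integrating by parts, this term contributes $\lesssim a^{-3/2}\eps^{9/2}\le\eps a^2$.

\medskip
\emph{Step 3. The term $G$ for $|\omega|\le\eps^{-1/3}$.} We combine Lemmas~\ref{lem:max}, \ref{lem:window}(iv) and~\ref{lem:entropy}. On $|\omega|\le a^{2/5}$ we have $D\preccurlyeq a^{-8/5}$, $\sigma^2\lesssim a^{2/3}$ and $H\lesssim a^{-1}$. The contribution is
\[
\preccurlyeq\eps^{5/2}a^{-7/15}+\eps^5a^{-13/5}\le2\eps^{1/30}a^2 .
\]
On a block at scale $\Omega\in[a^{2/5},\eps^{-1/3}]$ we have $D\preccurlyeq a^{-2}\Omega$, $\sigma^2\lesssim a^2\bar\Omega^{-3}$ and $H\lesssim\bar\Omega^{-1}$. The contribution is
\[
\preccurlyeq\eps^{5/2}\big(a^{-2/5}+\eps^{-1/6}\big)+\eps^{14/3}a^{-2}\le3\eps^{1/10}a^2 .
\]

\emph{Step 4. The term $G$ for $|\omega|>\eps^{-1/3}$.} By Lemma~\ref{lem:fast}, $L$ contributes $\preccurlyeq\eps^{5/2}$. For $Q=\P$ or $Q=\P_N$,
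\[
Q\big[\Lambda_{\eps^4}\mathbf 1_{|\omega|>\eps^{-1/3}}\big]\le C\eps^4\int\Lambda+\int_{|x|\ge\eps^{-1/3}/2}\Lambda(x)\big(g_{\eps^4}(x)+\|e_{\eps^4}\|_\infty\big)\rmd x .
\]
In the last integral $g_{\eps^4}\le C\eps^{2/3}$. By Lemma~\ref{lem:window}(i) and~\eqref{eq:e}, the contribution is $\preccurlyeq\eps^{1/2}a^2$. This completes the proof of~\eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We work on the event of Theorem~\ref{thm:field}(ii). Let $q=Kr_N$ and $\xi=\xi_q$, and define $p,y$ by~\eqref{eq:py}. Proposition~\ref{prop:reduction} applies by~\eqref{eq:closure}, with $\Delta=\lambda_N\eps^2$ and $\lambda_N\to\lambda$. Let $T_*$ be the largest time in $[0,T]$ such that
\begin{equation}\label{eq:boot}
|\xi|\le\eps^{17/8}\ \text{ on }[0,T_*],\qquad\|y\|\le a\ \text{ and }\ |p|\le Ra\ \text{ on }[t_0,T_*].
\end{equation}
The first bound holds strictly at time zero, by~\eqref{eq:N1}.

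\emph{Step 1. Times up to $t_0$.} On $\Gamma$ we have $|Z_t-Z_{t'}|\le C|\zeta|^{1/2}|t-t'|^{1/2}$. So~\eqref{eq:closure} and~\eqref{eq:boot} imply~\eqref{eq:A1}. By~\eqref{eq:N1}, the bound on $\xi$ cannot be saturated on $[0,t_0]$. Let $Z^\infty$ correspond to $q^\infty$. Since $|q-q^\infty|\le C(\|Z-Z^\infty\|+\eps^2)$, Gr\"onwall's lemma gives
\[
\|Z_{t_0}-Z^\infty_{t_0}\|\le C\eps^2e^{Ct_0}\le\eps .
\]
By Proposition~\ref{prop:pop}(i), $t_0|p(t_0)|^2\to1/k$ and $\|y_{t_0}\|\le Ct_0^{-3/2}$. In particular $T_*>t_0$.

\emph{Step 2. Admissibility.} On $[t_0,T_*]$, \eqref{eq:qp} gives $|q|\le CRa$. So $|\dot p|$ and the bracket in~\eqref{eq:y} are at most $CR^3a^{17/8}$. As $a$ varies slowly, \eqref{eq:y} and~\eqref{eq:qp} give the same bound for $\|y\|$ and $|q-p|$. Hence $(q,p)$ is admissible on $[0,T_*]$, and the bounds on $\xi$ and $y$ in~\eqref{eq:boot} hold strictly.

\emph{Step 3. The amplitude equation.} Multiply~\eqref{eq:p} by $\bar p$ and take real parts. Since $|q-p||\xi|\lesssim a^{17/4}$, and the other errors are $\lesssim a^5$, we obtain
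\[
\frac{c_1}2\frac{\mathrm d}{\mathrm dt}|p|^2=\lambda_N\eps^2|p|^2-c_3|p|^4+\Re(\bar q\xi)+o(a^4)
\]
uniformly on $[t_0,T_*]$. Integrate over a window and apply~\eqref{eq:N2}. Together with Step~1, this shows that $U_N(\tau)=\eps^{-2}|p(\eps^{-2}\tau)|^2$ is a $\delta_N$-solution on $[\eps^2t_0,\eps^2T_*]$ for
\[
h_N(u)=\frac2{c_1}\big(\lambda_Nu+\W_N(\sqrt u)\big),
\]
with a deterministic sequence $\delta_N\to0$.

\emph{Step 4. Conclusion.} By Theorem~\ref{thm:field}(i) and Corollary~\ref{cor:perturb}, $\sup|U_N/U-1|\to0$ in probability on a suitable space. The function $(\tau\wedge1)U(\tau)$ is almost surely bounded away from $0$ and $\infty$. Hence $|p|/a$ and $a/|p|$ are bounded in probability, uniformly on $[t_0,T_*]$. Since $R\to\infty$, the last bound in~\eqref{eq:boot} is also strict with probability tending to one, and then $T_*=T$. Finally $|q-p|=o(a)$ and $K\to K_c$, so $|p|$ may be replaced by $K_c|r_N|$.
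\end{proof}

\appendix

\section{Technical computations}\label{app}

\subsection{Deterministic estimates on a window}

\begin{lemma}\label{lem:window}
Let $[s,t]$ be a window of an admissible pair and $a=a(s)$. With the notation~\eqref{eq:LSG}, the following bounds hold uniformly in $z\in\T$ and $v,\eta,\Omega>0$.
\begin{enumerate}[(i)]
\item $\int\Lambda\lesssim1$, \ $\int\Lambda\min(\omega^2,1)\lesssim a^2$, \ and $\int\min(\Lambda,v)\lesssim(av)^{2/3}+a^2$.
\item $\|\Lambda-\Lambda_\eta\|_1+\|S-S_\eta\|_1\lesssim(\eta/a)^{2/3}+a^2$, \ $\|(S-S_\eta)'\|_1\lesssim a^{-3/2}\eta^{1/2}$, \ and $\|\Lambda-S\|_1\lesssim a^{1/60}$.
\item There are real $\alpha,\alpha'$ with $|\alpha|+|\alpha'|\lesssim1$ such that $\chi(\omega)=(t-s)\omega-\alpha/\omega-\alpha'/\omega^2$ satisfies
\[
\int_{|\omega|\ge\Omega}|Z_t-Z_se^{i\chi}|^2\rmd\omega\lesssim a^2\bar\Omega^{-2}.
\]
\item $|G|\lesssim a^{-1}$ and $\int_{-1}^1G^2\lesssim a^{2/3}$. If $\Omega\ge a$, then $|G|\lesssim\bar\Omega^{-1}$ on $|\omega|\ge\Omega$, and $\int_{|\omega|\ge\Omega}G^2\lesssim a^2\bar\Omega^{-3}$.
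\end{enumerate}
\end{lemma}

\begin{proof}
On the window, $|q|\lesssim a$.

\emph{Proof of (i).} The first bound follows from Lemma~\ref{lem:scat}(ii). Let $\mu=m_u(i)$, so that $|\mu|\lesssim a$ and $q-2\mu=2\dot\mu+\bar q\mu^2$. By Lemma~\ref{lem:scat}(ii) again,
\begin{align*}
\frac1\pi\int\frac{\omega^2\Lambda}{1+\omega^2}\rmd\omega&=\int_s^t\Big(\tfrac12|q|^2-\Re(\bar q\mu)\Big)\rmd u\\
&=|\mu(t)|^2+\int_s^t\Big(\tfrac12|q-2\mu|^2+|\mu|^2\Re(\bar q\mu)\Big)\rmd u .
\end{align*}
Moreover $\frac{\mathrm d}{\mathrm du}(p-2\mu)=-(p-2\mu)+\dot p-(q-p)+\bar q\mu^2$. Hence $|q-2\mu|\lesssim ae^{-(u-s)}+a^2$, which gives the second bound. For the third, split the integral at $|\omega|=(a^2/v)^{1/3}$.

\emph{Proof of (ii).} The function $\Lambda-\Lambda_\eta$ has integral zero. By Lemma~\ref{lem:scat}(iii), it is at most $\min(\Lambda,\eta a^{-2})$. So (i) bounds its $L^1$ norm. The two bounds on $S-S_\eta$ follow by integrating against $\pi_\eta(v)\,\mathrm dv$ the elementary inequalities
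\[
\|\varphi_x(\cdot+v)-\varphi_x\|_1\le Cx^{4/3}|v|^{2/3},\qquad\|\varphi_x'(\cdot+v)-\varphi_x'\|_1\le C(x|v|)^{1/2}.
\]

For the last bound, cut the window into $O(a^{-1+1/32})$ intervals $J$ of length at most $a^{-1-1/32}$. Let $p_J$ be the value of $p$ at the start of $J$. On $J$ we have $|q-p_J|+|p-p_J|\lesssim a^{1+3/32}$. Let $A_J$ be the matrix of the system~\eqref{eq:dirac} with $q=p_J$ and $\zeta=\omega$. Its square is the scalar $(|p_J|^2-\omega^2)/4$. Distinguishing $|\omega|\le2|p_J|$ from $|\omega|>2|p_J|$, we find for $u\le|J|$
\[
\|e^{uA_J}\|\le\Theta\,e^{u\varphi_{|p_J|}(\omega)/2},\qquad\Theta=C(1+|p_J||J|)\lesssim a^{-1/32}.
\]
Since $\Theta\int_J|q-p_J|\lesssim a^{1/32}$, Gr\"onwall's lemma gives the same bound, up to a constant, for the true propagator over $J$. Also $|\varphi_{|p_J|}-\varphi_{|p|}|\lesssim a^{1+3/64}$ on $J$. Multiplying the propagators gives
\[
\Lambda-S\le\log\|M(t,s)\|^2-S\lesssim a^{-1+1/32}\log(1/a)\lesssim a^{-1+1/40}.
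\]
By (i), $\int(\Lambda-S)_+\lesssim a^{1/60}$. We conclude because $|\int(\Lambda-S)|=\frac\pi2|\int_s^t(|q|^2-|p|^2)|\lesssim a$.

\emph{Proof of (iii).} For $z\in\T$ and real $\omega$, the phase of $Z$ has derivative $\omega-\Im(\bar qZ)$. By Lemma~\ref{lem:scat}(i),
\[
Z_t=Z_s\exp\big(i\omega(t-s)-i\Im\Psi-2i\arg(1+\beta Z_s)\big).
\]
The square of $\arg(1+\beta Z_s)$ is at most $C|\beta|^2\le C\Lambda$, which is handled by (i). Next, $\Im\Psi$ is the Hilbert transform $\mathsf H\Lambda$. Using $\frac1{\omega-x}=\frac1\omega+\frac x{\omega^2}+\frac{x^2}{\omega^2(\omega-x)}$ for $|x|\le1$, we get
\[
\Im\Psi=\frac\alpha\omega+\frac{\alpha'}{\omega^2}+\frac{\mathsf H(x^2\Lambda\mathbf 1_{|x|\le1})}{\omega^2}+\mathsf H(\Lambda\mathbf 1_{|x|>1}),
\]
with $|\alpha|,|\alpha'|\le\int\Lambda$. The weak type $(1,1)$ inequality for $\mathsf H$ implies $\int\min(|\mathsf Hf|,1)^2\le C\|f\|_1$. We apply it to the last two terms, with $\omega^{-2}\le\bar\Omega^{-2}$, and use (i).

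\emph{Proof of (iv).} We have $G=2\Re\Phi+(\Lambda-\Lambda_{\eps^4})$, where $\Phi=\log(1+\beta Z_s)$. By (ii), $\|\Lambda-\Lambda_{\eps^4}\|_1\lesssim a^2$. The functions $L$, $\Lambda$ and $\Lambda_{\eps^4}$ are bounded by $\int_s^t|q|\lesssim a^{-1}$, so $\int(\Lambda-\Lambda_{\eps^4})^2\lesssim a$.

As $\sup|\beta|<1$, the function $\Phi$ is bounded and holomorphic in the upper half-plane. Poisson's formula for $\Re(\Phi^2)$ gives
\[
\int(\Re\Phi)^2\pi_1\le\int(\Im\Phi)^2\pi_1+|\Phi(i)|^2 .
\]
Now $|\Im\Phi|\le C|\beta|$, and $|\beta(i)|^2\le\int|\beta|^2\pi_1\le\int\min(\Lambda,1)\lesssim a^{2/3}$, which tends to zero. The right side is therefore $\lesssim a^{2/3}$. This proves the bound on $[-1,1]$.

Finally, let $|\omega|\ge\Omega\ge a$ and $\eta=a^2/\bar\Omega\ge\eps^4$. By Lemma~\ref{lem:scat}(iii), both $\Lambda(\omega)$ and $\Lambda_{\eps^4}(\omega)$ are at most
\[
\eta a^{-2}+\Lambda_\eta(\omega)\le\eta a^{-2}+C\eta\bar\Omega^{-2}\int\Lambda+\eta^{-1}\int_{|x|\ge\bar\Omega/2}\Lambda\lesssim\bar\Omega^{-1}.
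\]
Also $|\Re\Phi|\le-\log(1-|\beta|)\le\Lambda+\sqrt\Lambda$. In this range we thus have $|G|\lesssim\bar\Omega^{-1}$ and $G^2\lesssim\bar\Omega^{-1}(\Lambda+|\Lambda-\Lambda_{\eps^4}|)$. Integrating gives the last bound.
\end{proof}

\subsection{Entropy on an interval of frequencies}

\begin{lemma}\label{lem:entropy}
Let $I$ be a bounded interval and $\eps\le a\le a(t_0)$. Consider, for all admissible pairs, the functions $Z_t$ with $a(t)\ge a/2$, and the functions $G$ of the windows with $a(s)\ge a$. Multiplied by $\mathbf 1_I(\omega)$, they form a class of entropy $\preccurlyeq a^{-2}|I|+a^{-1}$.
\end{lemma}

\begin{proof}
All times involved satisfy $t\preccurlyeq a^{-2}$ and $\ell:=\int_0^t|q|\preccurlyeq a^{-1}$. Let $\psi$ solve~\eqref{eq:dirac} with $\psi(0)=(z,1)$. Then $Z_t=\psi_1(t)/\psi_2(t)$ and
\[
G=\log|\psi_2(t)|^2-\log|\psi_2(s)|^2-\log|M_{22}(t,s;\omega+i\eps^4)|^2+\eps^4(t-s),
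\]
with $|\psi_2|\ge e^{-\ell/2}$ and $|M_{22}|\ge1$.

The entries of the propagators are entire in $\zeta$ and bounded by $\exp((\ell+t|\Im\zeta|)/2)$. Expand them at the midpoint of $I$, and let $\varrho=|I|+\eps^4$. By Cauchy's estimates on the circle of radius $2\varrho$, truncation at degree $d$ makes an error at most $2^{-d}e^{\ell/2+t\varrho}$ on the disc of radius $\varrho$. For some $d\preccurlyeq a^{-2}|I|+a^{-1}$, we therefore change $Z_t$ and each logarithm by at most $1/N$ if we replace $\psi_1,\psi_2,M_{22}$ by polynomials of degree $d$ in $\omega$ that are affine in $z$.

For such polynomials $Q_1,Q_2$, with $Q_2\neq0$ on $\T\times I$, the subgraphs of $\Re(Q_1/Q_2)$ and $\log|Q_2|^2$ are the sets of $(z,\omega,v)$ where
\[
\Re(Q_1\bar Q_2)-v|Q_2|^2>0,\qquad\text{respectively}\qquad|Q_2|^2-e^v>0 .
\]
The imaginary part is similar. These expressions lie in a fixed vector space of dimension $O(d)$, so the VC criterion applies. The constant $\eps^4(t-s)$ adds $O(\log N)$ to the entropy.
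\end{proof}

\subsection{Fast oscillators}

\begin{lemma}\label{lem:fast}
Let $\Omega=\eps^{-1/3}$, and let $f$ range over the functions $Z_t$ and $\int_0^t\bar qZ_u\rmd u$, for all admissible pairs and times. Then $\E\sup_f|(\P_N-\P)[f\mathbf 1_{|\omega|>\Omega}]|\preccurlyeq N^{-1/2}$.
\end{lemma}

\begin{proof}
Let $w(l,\tau)=1+|l|+|\tau|/N$ on $\mathbb Z\times\R$. Let $\mathfrak A$ be the space of functions on $\T\times\{|\omega|>\Omega\}$ of the form $\int z^le^{i\tau\omega}\mu(\mathrm dl,\mathrm d\tau)$, normed by the infimum of $\int w\rmd|\mu|$. It is a Banach algebra, stable under conjugation. Its closed balls are convex and, by Prokhorov's theorem, closed under pointwise limits. So norms of time integrals can be estimated under the integral sign.

We have $\|z\|_{\mathfrak A}\le2$, and $\|e^{i\omega u}\|_{\mathfrak A}\le2$ for $|u|\le T$. Also $\|1/\omega\|_{\mathfrak A}\le C/\Omega$, by scaling, since $1/\omega$ agrees on $|\omega|\ge1$ with a function in $H^2(\R)$. Furthermore,
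\[
\E\sup_{l,\tau}\frac{|(\P_N-\P)[z^le^{i\tau\omega}\mathbf 1_{|\omega|>\Omega}]|}{w(l,\tau)}\preccurlyeq N^{-1/2}.
\]
Indeed, the range $w\ge\sqrt N$ is trivial and $\P(|\omega|>N)\le C/N$. The remaining functions have a uniform $1/N$-net of polynomial size, so Lemma~\ref{lem:max} applies. It thus suffices to show that $\|f\|_{\mathfrak A}\le C$.

Let $\tilde p$ be equal to $p$ after $t_0$, and to the step approximation of $q$ with mesh $\Omega^{-1/2}$ before $t_0$. By~\eqref{eq:A1}, \eqref{eq:A2} and $\gamma<1/8$,
\[
\int|q-\tilde p|=o(1),\qquad\sup|\tilde p|+\int|\mathrm d\tilde p|+\int|\tilde p||q|=o(\Omega),
\]
uniformly over admissible pairs. The function $Y_t=e^{-i\omega t}Z_t$ solves
\[
\dot Y=\tfrac12\big(qe^{-i\omega t}-\bar qe^{i\omega t}Y^2\big),\qquad Y_0=z.
\]
By Picard iteration, it stays in $\mathfrak A$ and is Lipschitz in time as long as its norm is bounded. Suppose that $\|Y\|_{\mathfrak A}\le3$ on $[0,t]$, so that $\|\dot Y\|_{\mathfrak A}\le C|q|$. For $j=0,1,2$, write $q=\tilde p+(q-\tilde p)$ and integrate by parts in the first term:
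\[
\Big\|\int_0^t\bar qe^{i\omega u}Y_u^j\rmd u\Big\|_{\mathfrak A}\le\frac C\Omega\Big(\sup|\tilde p|+\int|\mathrm d\tilde p|+\int|\tilde p||q|\Big)+C\int|q-\tilde p|=o(1).
\]
The cases $j=0,2$ give $\|Y_t\|_{\mathfrak A}\le2+o(1)$, so the bound $3$ is never reached. This bounds $Z_t$, and the case $j=1$ bounds $\int_0^t\bar qZ$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{C13} H. Chiba. Continuous limit of the moments system for the globally coupled phase oscillators. arXiv:1003.5024.
\bibitem{C15} H. Chiba. A proof of the Kuramoto conjecture for a bifurcation structure of the infinite-dimensional Kuramoto model. \emph{Ergodic Theory Dynam. Systems} 35 (2015).
\bibitem{CHK13} C. Choi, M. Ha and B. Kahng. Extended finite-size scaling of synchronized coupled oscillators. \emph{Phys. Rev. E} 88 (2013).
\bibitem{CD12} F. Collet and P. Dai Pra. The role of disorder in the dynamics of critical fluctuations of mean field models. \emph{Electron. J. Probab.} 17 (2012).
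\bibitem{CS83} W. Craig and B. Simon. Subharmonicity of the Lyaponov index. \emph{Duke Math. J.} 50 (1983).
\bibitem{D90} H. Daido. Intrinsic fluctuations and a phase transition in a class of large populations of interacting oscillators. \emph{J. Stat. Phys.} 60 (1990).
\bibitem{Da83} D. A. Dawson. Critical dynamics and fluctuations for a mean-field model of cooperative behavior. \emph{J. Stat. Phys.} 31 (1983).
\bibitem{De06} S. A. Denisov. Continuous analogs of polynomials orthogonal on the unit circle and Krein systems. \emph{Int. Math. Res. Surv.} (2006).
\bibitem{D16} H. Dietert. Stability and bifurcation for the Kuramoto model. \emph{J. Math. Pures Appl.} 105 (2016).
\bibitem{DF18} H. Dietert and B. Fernandez. The mathematics of asymptotic stability in the Kuramoto model. \emph{Proc. R. Soc. A} 474 (2018).
\bibitem{DD26} C. Dombry and J.-J. Duchamps. A functional central limit theorem for kernel gradient flow and infinitesimal gradient boosting. arXiv:2606.25494.
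\bibitem{GLS90} G. Gripenberg, S.-O. Londen and O. Staffans. \emph{Volterra Integral and Functional Equations}. Cambridge University Press, 1990.
\bibitem{HCPT07} H. Hong, H. Chat\'e, H. Park and L.-H. Tang. Entrainment transition in populations of random frequency oscillators. \emph{Phys. Rev. Lett.} 99 (2007).
\bibitem{HCTP15} H. Hong, H. Chat\'e, L.-H. Tang and H. Park. Finite-size scaling, dynamic fluctuations, and hyperscaling relation in the Kuramoto model. \emph{Phys. Rev. E} 92 (2015).
\bibitem{K75} Y. Kuramoto. Self-entrainment of a population of coupled non-linear oscillators. \emph{Lecture Notes in Physics} 39, Springer, 1975.
\bibitem{L05} C. Lancellotti. On the Vlasov limit for systems of nonlinearly coupled oscillators without noise. \emph{Transport Theory Statist. Phys.} 34 (2005).
\bibitem{LYK14} M. J. Lee, S. D. Yi and B. J. Kim. Finite-time and finite-size scaling of the Kuramoto oscillators. \emph{Phys. Rev. Lett.} 112 (2014).
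\bibitem{LP17} E. Lu\c{c}on and C. Poquet. Long time dynamics and disorder-induced traveling waves in the stochastic Kuramoto model. arXiv:1505.00497.
\bibitem{MMS09} S. A. Marvel, R. E. Mirollo and S. H. Strogatz. Identical phase oscillators with global sinusoidal coupling evolve by M\"obius group action. \emph{Chaos} 19 (2009).
\bibitem{OG25} O. E. Omel'chenko and G. A. Gottwald. Mean-field approach to finite-size fluctuations in the Kuramoto--Sakaguchi model. arXiv:2511.03700.
\bibitem{OA08} E. Ott and T. M. Antonsen. Low dimensional behavior of large systems of globally coupled oscillators. \emph{Chaos} 18 (2008).
\bibitem{PP24} S.-C. Park and H. Park. Finite-size scaling of the Kuramoto model at criticality. \emph{Phys. Rev. E} 110 (2024).
\bibitem{S00} S. H. Strogatz. From Kuramoto to Crawford: exploring the onset of synchronization in populations of coupled oscillators. \emph{Physica D} 143 (2000).
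\bibitem{vdV98} A. W. van der Vaart. \emph{Asymptotic Statistics}. Cambridge University Press, 1998.
\bibitem{vW96} A. W. van der Vaart and J. A. Wellner. \emph{Weak Convergence and Empirical Processes}. Springer, 1996.
\bibitem{WS94} S. Watanabe and S. H. Strogatz. Constants of motion for superconducting Josephson arrays. \emph{Physica D} 74 (1994).
\end{thebibliography}

\end{document}
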